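\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Stable solutions for the half-Laplacian]{Stable solutions of semilinear equations for the half-Laplacian are bounded up to dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interior H\"older estimate, independent of the nonlinearity, for stable solutions of $(-\Delta)^{1/2}u=f(u)$ in dimensions $d\le 8$, where $f$ is any non-negative non-decreasing $C^1$ function. This is the conjectured range, and the estimate fails for $d\ge9$. It follows that extremal solutions in smooth convex domains are bounded for $d\le8$. We regard the derivatives of $u$ as zero-energy solutions of a non-local Schr\"odinger operator and recover its potential from them. This turns stability into a quadratic inequality in which $f$ no longer appears. We then combine nine such inequalities into a form which is positive definite in dimension eight.
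\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper answers the following question. Write $P=(-\Delta)^{1/2}$, and let $u$ solve
\begin{equation}\label{eq}
Pu=f(u)
\end{equation}
in a ball of $\R^d$. Call $u$ stable if the non-local Schr\"odinger operator $H=P-V$, with $V=f'(u)$, is non-negative on that ball. For which $d$ is a stable solution bounded in the interior by an integral norm of $u$ alone, whatever the non-negative non-decreasing function $f$? We show that the answer is $d\le8$. The starting point is that $H\partial_ju=0$, so that the solution determines the potential:
\begin{equation}\label{readoff}
V=\frac{P\partial_ju}{\partial_ju}\quad\text{wherever }\partial_ju\ne0 .
\end{equation}

\medskip\noindent
\textbf{Regularity of stable solutions.}
For the Laplacian the question goes back to the work of Joseph and Lundgren \cite{JL} and of Crandall and Rabinowitz \cite{CR} on exponential and power nonlinearities. Brezis \cite{B} raised it for general $f$. Boundedness in the optimal range $d\le9$ was proved by Cabr\'e and Capella \cite{CC} for radial solutions, and by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} in general.

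For $(-\Delta)^s$ the problem was introduced by Ros-Oton and Serra \cite{RS}. They proved that extremal solutions are bounded if $f$ is convex and $d<4s$, or if $ff''/(f')^2$ has a limit at infinity and $d<10s$. They also determined when the singular solution $-2s\log|x|$ of the exponential equation is stable; for $s=1/2$ this happens exactly when $d\ge9$. The expected range for the half-Laplacian is therefore $d\le8$. It was reached for $f(u)=e^u$ in domains with symmetries by Ros-Oton \cite{R}, and for radial solutions by Sanz-Perela \cite{S}. For general nonlinearities and no symmetry, the best result known to us is that of Cabr\'e and Sanz-Perela \cite{CS}. They obtained a universal H\"older estimate for non-negative convex $f$ when $d\le4$, and recorded the range $d\le8$ as open.

\medskip\noindent
\textbf{Potentials recovered from zero-energy solutions.}
Our point of view resembles that of Ascione and L\H orinczi \cite{AL}. They treat the potential of a non-local Schr\"odinger operator as the unknown, express it as a quotient such as \eqref{readoff} through a zero-energy solution, and derive its properties from those of the solution. We apply this to the example of Section 6. For the linearization of \eqref{eq} in general, nothing quantitative is known about $V$. The zero-energy solutions now have nodes, so we use \eqref{readoff} in the multiplied form
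\begin{equation}\label{mult}
V\,X\cdot\nabla u=X\cdot\nabla Pu\quad\text{for every vector field }X .
\end{equation}
Since $V\ge0$, stability has the dual form $\ip{g}{P^{-1}g}\le\int g^2/V$, familiar from the Birman--Schwinger principle. For $g=X\cdot\nabla Pu$, relation \eqref{mult} removes $V$ from both sides.

The arguments of \cite{CFRS,CS} test stability with a weighted multiple of $x\cdot\nabla u$. We use the same radial field, but in the dual inequality, which is stronger and also detects oscillations in the angular variables. We add to it eight weighted special conformal fields. The device of summing second variations over conformal fields is due to Lawson and Simons \cite{LS}.

\medskip\noindent
\textbf{Outline of results.}
\begin{trivlist}
\item[\;(1)] \emph{A quadratic inequality.} Proposition \ref{upper} bounds from above a quadratic form in $f(u)$ whose coefficients do not depend on $f$.
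\item[\;(2)] \emph{Positivity.} Proposition \ref{lower} shows that this form is positive definite for $d=8$.
\item[\;(3)] \emph{Boundedness and continuity.} Theorem \ref{main}, our main result, is a universal interior H\"older estimate for $d\le8$. Corollary \ref{extremal} applies it to extremal solutions.
\item[\;(4)] \emph{Optimality.} Theorem \ref{nogo} shows that the estimate fails for $d\ge9$.
\end{trivlist}
We do not treat other powers of the Laplacian, nor boundary regularity in non-convex domains. We need no convexity of $f$, but unlike \cite{CS} we assume that $f$ is non-decreasing, as it is in the problem of extremal solutions.

Section 2 collects the facts about $P$ that we need. Sections 3--6 prove the four items above in this order. An elementary inequality used in Section 4 is proved in the Appendix.

\section{The half-Laplacian and its inverse}

\subsection{Stable solutions and localization}
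Let $B_R$ be the ball of radius $R$ centered at the origin, and put
\[
\|u\|_*=\int_{\R^d}\frac{|u(x)|}{(1+|x|)^{d+1}}\,dx .
\]
Since $|P\varphi(x)|\le C_\varphi(1+|x|)^{-d-1}$ for $\varphi\in C_c^\infty(\R^d)$, the distribution $Pu$ is defined whenever $\|u\|_*<\infty$.

\begin{assumption}\label{ass}
$B\subset\R^d$ is a ball, $u\in C^1(B)$ and $\|u\|_*<\infty$. The function $f$ is $C^1$ on an interval containing $u(B)$, with $f\ge0$ and $f'\ge0$. Equation \eqref{eq} holds in $B$ in the sense of distributions, and
\begin{equation}\label{stab}
\int f'(u)\varphi^2\,dx\le\ip{\varphi}{P\varphi},\qquad\varphi\in C_c^\infty(B).
\end{equation}
\end{assumption}

Locally bounded solutions are $C^1$ by standard interior regularity. By density, \eqref{stab} holds for all $\varphi\in H^{1/2}(\R^d)$ with compact support in $B$. The assumption is preserved by translations and dilations, with $f$ multiplied by a constant.

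It is also preserved when $u$ is extended to a higher dimension as a function independent of the new variables. Indeed, the equation is unchanged, and \eqref{stab} follows by slicing, since $|(\xi',\xi'')|\ge|\xi'|$. The norm $\|u\|_*$ changes by a bounded factor. Therefore \emph{we take $d=8$ from now until the end of the proof of Theorem \ref{main}.} The inverse of $P$ is then convolution with $G(x)=c|x|^{-7}$, and we write $Gg=G*g$. The letters $C,c,\kappa$ denote positive constants independent of $u$ and $f$.

\begin{lem}\label{loc}
Let Assumption \ref{ass} hold, and let $\zeta\in C_c^\infty(B)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $B_R$. Then for $R'<R$
\[
\int\zeta f(u)\,dx\le C\|u\|_*,\qquad\|u-G(\zeta f(u))\|_{C^2(B_{R'})}\le C\|u\|_*,
\]
where $C$ depends on $\zeta,R,R'$.
\end{lem}

\begin{proof}
The first bound follows from $\int\zeta f(u)=\int uP\zeta$. As $f\ge0$, the function $w=u-G(\zeta f(u))$ then satisfies $\|w\|_*\le C\|u\|_*$. Also $Pw=0$ in $B_R$. Choose $\chi\in C_c^\infty(B_R)$ equal to $1$ near $\overline B_{R'}$, and for $x\in\overline B_{R'}$ put
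\[
\Gamma_x=P\big((1-\chi)G(\cdot-x)\big)=\delta_x-P\big(\chi G(\cdot-x)\big).
\]
The first expression shows that $\Gamma_x(y)$ is smooth in $(x,y)$. The second shows that it is $O((1+|y|)^{-9})$ together with its $x$-derivatives. For $g$ supported in $\overline B_{R'}$,
\begin{equation}\label{cut}
P(\chi Gg)=g-\int g(x)\Gamma_x\,dx .
\end{equation}
Testing $Pw=0$ with $\chi Gg$, $g\in C_c^\infty(B_{R'})$, gives $w(x)=\int w\,\Gamma_x$ in $B_{R'}$. The second bound follows.
\end{proof}

\subsection{Homogeneous functions}
Write $x=r\theta$ with $r=|x|$, and define
\[
\psi(w)=\sqrt2\,\frac{\Gamma(\frac{w+1}2)}{\Gamma(\frac w2)},\qquad\Lambda_\ell(z)=\psi(\ell-z)\,\psi(\ell+7+z).
\]
Note that $\psi(w)\psi(w+1)=w$. We use the classical formula (see \cite{Y,DKK})
\begin{equation}\label{hom}
G(r^{z-1}Y)=\Lambda_\ell(z)^{-1}r^zY,\qquad-7<\re z<0,
\end{equation}
valid for every spherical harmonic $Y$ of degree $\ell$. For $\xi\in\R$ we set
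\[
k=\ell+3,\qquad y=\xi^2,\qquad\rho=k^2+y,\qquad m_k=\Lambda_\ell(-\tfrac72+i\xi)=|\psi(k+\tfrac12+i\xi)|^2 .
\]
The last expression also defines $m_2$. The functional equation of $\psi$ gives
\begin{equation}\label{rec}
m_km_{k+1}=(k+\tfrac12)^2+y,\qquad|\Lambda_\ell(i\xi)|^2=\frac{\Pi_1\Pi_3}{\rho\,\Pi_2},
\end{equation}
where $\Pi_j=\big((k-j)^2+y\big)\big((k+j)^2+y\big)$.

\begin{lem}\label{mbound}
For $k\ge2$,
\[
1-\frac{y+\frac14}{2\rho^2}\le\frac{m_k}{\sqrt{\rho+\frac14}}\le1 .
\]
\end{lem}

\begin{proof}
Fix $y$ and put $e_k=m_k^2/(k^2+y+\frac14)$. By \eqref{rec},
\[
e_ke_{k+1}=h_k:=\Big(1+\frac{y+\frac14}{((k+\frac12)^2+y)^2}\Big)^{-1}.
\]
Since $h_k$ increases with $k$, we have $e_k\le e_{k+2}$. Stirling's formula gives $e_k\to1$, so $e_k\le1$. Hence $e_k\ge h_k\ge(1+(y+\frac14)\rho^{-2})^{-1}$, which implies the lower bound.
\end{proof}

\section{Elimination of the potential}

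For $\mu\in C_c^1(\R^8)$ and a vector field $X$, define
\[
Q_X(\mu)=\ip{X\cdot\nabla\mu}{G(X\cdot\nabla\mu)}-\ip{X\cdot\nabla\mu}{X\cdot\nabla G\mu}.
\]
For $0<\delta\le\frac14$ we will use the fields
\begin{equation}\label{fields}
X_0=2r^{-5/2-\delta}\theta,\qquad X_j=r^{-5/2-\delta}(e_j-2\theta_j\theta),\quad j=1,\dots,8 .
\end{equation}
For these fields all the integrals converge absolutely, and $X_j\cdot\nabla\mu\in L^{16/9}\subset\dot H^{-1/2}$. Fix $\zeta\in C_c^\infty(B_3)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_2$.

\begin{prop}\label{upper}
Let Assumption \ref{ass} hold in a ball containing $\overline B_4$. Put
\[
\mu=\zeta f(u),\qquad K=\|u\|_*,\qquad M=K+\sup_{B_4}|u| .
\]
Then $Q_{X_j}(\mu)\le CK^{6/7}M^{8/7}$ for $j=0,\dots,8$.
\end{prop}

\begin{proof}
\emph{Step 1: bounds on $\mu$.} Let $v=G\mu$ and $w=u-v$. Lemma \ref{loc} gives $\int\mu\le CK$ and $\|w\|_{C^2(B_1)}\le CK$. Applying the lemma with a cut-off equal to $1$ on $B_{7/2}$, and using $f\ge0$, we also get $v\le CM$ on $B_3$. Thus
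\begin{equation}\label{mubounds}
\ip{\mu}{G\mu}\le CKM,\qquad\int\mu\,|x|^{-7}\le CM,\qquad\int\mu\,|x|^{-4}\le CK^{3/7}M^{4/7},
\end{equation}
the last bound by H\"older's inequality. Note that $KM\le K^{6/7}M^{8/7}$.

\smallskip\noindent
\emph{Step 2: the dual inequality.} Let $X=X_j$ and $\widetilde X=\zeta_0X$, where $\zeta_0\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. By \eqref{mult},
\[
g:=\widetilde X\cdot\nabla\mu=V\,\widetilde X\cdot\nabla u .
\]
Take $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$, and let $\varphi=\chi Gg\in H^{1/2}$. From $V(\varphi-\widetilde X\cdot\nabla u)^2\ge0$ and \eqref{stab} we obtain
\[
2\ip{g}{Gg}-\ip{g}{\widetilde X\cdot\nabla u}\le\int V\varphi^2\le\ip{\varphi}{P\varphi}.
\]
By \eqref{cut}, the right-hand side equals $\ip g{Gg}-\iint g(x)E(x,y)g(y)\,dx\,dy$, where $E(x,\cdot)=G(\chi\Gamma_x)$ is smooth on $\overline B_1\times\overline B_1$. Therefore
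\[
Q_{\widetilde X}(\mu)\le\ip{g}{\widetilde X\cdot\nabla w}-\iint g(x)E(x,y)g(y)\,dx\,dy .
\]
We integrate by parts to remove all derivatives from $\mu$. On $B_1$ we have $|\dv(\widetilde X(\widetilde X\cdot\nabla w))|\le CK|x|^{-7}$ and $|\widetilde X|+|\dv\widetilde X|\le C|x|^{-4}$. Hence \eqref{mubounds} gives
\begin{equation}\label{tilde}
Q_{\widetilde X}(\mu)\le CK\int\mu|x|^{-7}+C\Big(\int\mu|x|^{-4}\Big)^2\le CK^{6/7}M^{8/7}.
\end{equation}

\smallskip\noindent
\emph{Step 3: removal of the cut-off.} Denote the components of $X$ by $X^i$ and sum over repeated indices. Since $\nabla G\mu=G\nabla\mu$, symmetrization gives
\[
Q_X(\mu)=\iint G(x-y)S^X_{ij}(x,y)\,\partial_i\mu(x)\,\partial_j\mu(y)\,dx\,dy,
\]
where
\[
S^X_{ij}(x,y)=X^i(x)X^j(y)-\tfrac12X^i(x)X^j(x)-\tfrac12X^i(y)X^j(y).
\]
Put $S=S^X-S^{\widetilde X}$ and $\mathcal K=\partial_{x_i}\partial_{y_j}(G(x-y)S_{ij})$, in the sense of distributions. We estimate $\mathcal K$ on $B_3\times B_3$. It vanishes on $B_{1/2}\times B_{1/2}$.

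If $|x|<\frac14$ and $|y|\ge\frac12$, then $G(x-y)$ is smooth, and the terms of $S$ that are quadratic in $X(x)$ cancel. Thus $|\mathcal K|\le C|x|^{-4}$ there. The same holds with $x$ and $y$ exchanged.

If $|x|,|y|\ge\frac14$, then $S$ is smooth. Write $S=S'+S''$, with $S'$ symmetric and $S''$ antisymmetric in $(i,j)$. The symmetric part of $S^X$ is $-\frac12(X^i(x)-X^i(y))(X^j(x)-X^j(y))$. So $S'$ vanishes to second order on the diagonal, and contributes $O(|x-y|^{-7})$ to $\mathcal K$. In the contribution of $S''$ the second derivatives of $G$ cancel by antisymmetry, leaving
\[
(\partial_iG)(x-y)\,(\partial_{x_j}+\partial_{y_j})S''_{ij}+G(x-y)\,\partial_{x_i}\partial_{y_j}S''_{ij}.
\]
As $S''$ vanishes on the diagonal, so does $(\partial_{x_j}+\partial_{y_j})S''_{ij}$. This contribution is therefore also a function of size $O(|x-y|^{-7})$.

Since $\mu\ge0$, these bounds and \eqref{mubounds} yield
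\[
|Q_X(\mu)-Q_{\widetilde X}(\mu)|=\Big|\iint\mathcal K\,\mu(x)\mu(y)\,dx\,dy\Big|\le C\ip\mu{G\mu}+CK\int\mu|x|^{-4}\le CKM .
\]
Together with \eqref{tilde}, this proves the proposition.
\end{proof}

\section{Positivity of the quadratic form}

\subsection{Diagonalization}
Let $Y$ run over a real orthonormal basis of spherical harmonics. Put $h_Y(r)=\int_{S^7}h(r\theta)Y(\theta)\,d\theta$, and for $\mu\in C_c^1(\R^8)$ define
\[
\widehat\mu_Y(z)=\int_0^\infty\mu_Y(r)r^{-z}\,dr,\qquad\re z<1 .
\]
For $z=\delta+i\xi$ and $k=\ell+3$, let
\begin{align*}
N_\delta&=\frac{4|z-1|^2}{m_k}+\frac{k+3}{2k}\,\frac{|k-4+z|^2}{m_{k+1}}+\frac{k-3}{2k}\,\frac{|k+4-z|^2}{m_{k-1}},\\
Z_\delta&=5(\bar z-1)z+k^2-9,\qquad T_\delta=\Big|\frac{Z_\delta}{\Lambda_\ell(z)}\Big| .
\end{align*}
For $\ell=0$ the quotient $z/\Lambda_0(z)$ is regular at $z=0$. So for each $\ell$, the functions $N_\delta$ and $T_\delta$ are continuous in $(\delta,\xi)\in[0,\frac14]\times\R$.

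\begin{lem}\label{diag}
For $0<\delta\le\frac14$ and $\mu\in C_c^1(\R^8)$,
\[
\sum_{j=0}^8Q_{X_j}(\mu)=\frac1{2\pi}\sum_Y\int_\R\Big(N_\delta-\re\frac{Z_\delta}{\Lambda_\ell(z)}\Big)|\widehat\mu_Y(z)|^2\,d\xi,
\]
where $\ell$ is the degree of $Y$.
\end{lem}

\begin{proof}
In the variables $(\log r,\theta)$ the function $r^{1-\delta}\mu$ belongs to $H^1(\R\times S^7)$. Its Fourier expansion writes $\mu$ as a superposition of the modes $r^{z-1}Y$, with coefficients $\widehat\mu_Y(z)$.

Consider the first term of $Q_{X_j}$. Let $h=r^\ell Y$, which is a harmonic polynomial. On the sphere $\theta_jY=Y_j^++Y_j^-$, where $Y_j^-=\partial_jh/(2\ell+6)$ and $Y_j^\pm$ has degree $\ell\pm1$. From $\int_{S^7}|\nabla h|^2=\ell(2\ell+6)$ we get
\[
\sum_{j=1}^8\|Y_j^\pm\|^2=\frac{k\pm3}{2k}.
\]
The tangential part of $e_j$ acts on $Y$ as $\partial_jh-\ell\theta_jY=-\ell Y_j^++(\ell+6)Y_j^-$. Hence
\begin{align*}
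X_0\cdot\nabla(r^{z-1}Y)&=2(z-1)\,r^{-9/2+i\xi}\,Y,\\
X_j\cdot\nabla(r^{z-1}Y)&=r^{-9/2+i\xi}\big(-(k-4+z)Y_j^++(k+4-z)Y_j^-\big),\quad j\ge1 .
\end{align*}
After conjugation by the appropriate powers of $r$, the operator $G$ is a convolution on $\R\times S^7$ with an integrable kernel. By \eqref{hom}, it divides the above modes by $m_k$, $m_{k+1}$ or $m_{k-1}$ according to their degree. The sum over $j$ is invariant under rotations, so by Schur's lemma it has no cross terms between different $Y$. Plancherel's theorem now gives the term $N_\delta$.

For the second term put $v=G\mu$. The matrix $I-2\theta\otimes\theta$ is orthogonal, so
\[
\sum_{j=0}^8(X_j\cdot\nabla\mu)(X_j\cdot\nabla v)=r^{-7-2\delta}\big(5\,(r\partial_r\mu)(r\partial_rv)+\nabla_\theta\mu\cdot\nabla_\theta v\big).
\]
By \eqref{hom}, for $-7<\re z<0$,
\[
\int_0^\infty v_Y\,r^{-z}\frac{dr}r=\frac{\widehat\mu_Y(z)}{\Lambda_\ell(z)},\qquad\int_0^\infty(r\partial_rv)_Y\,r^{-z}\frac{dr}r=\frac{z\,\widehat\mu_Y(z)}{\Lambda_\ell(z)} .
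\]
Since $v\in C^1$, we have $r\partial_rv=O(r)$ at the origin, and also $v_Y=O(r)$ if $\ell\ge1$. Thus the second identity, and the first one for $\ell\ge1$, extend analytically to $\re z<1$. Plancherel's theorem on the line $\re z=\delta$, with $\ell(\ell+6)=k^2-9$, gives the term $\re(Z_\delta/\Lambda_\ell(z))$.
\end{proof}

\subsection{Lower bound on the symbol}
The following inequality is where the dimension matters. It is proved in the Appendix.

\begin{lem}\label{key}
There is $\kappa>0$ such that $N_0-T_0\ge\kappa\rho^{-1/2}$ for all integers $k\ge3$ and all $\xi\in\R$.
\end{lem}

\begin{prop}\label{lower}
There are $\delta\in(0,\frac14]$ and $\kappa>0$ such that for every $\mu\in C_c^1(\R^8)$
\[
\sum_{j=0}^8Q_{X_j}(\mu)\ge\kappa\sum_Y\int_\R\frac{|\widehat\mu_Y(\delta+i\xi)|^2}{\sqrt{(\ell+3)^2+\xi^2}}\,d\xi .
\]
\end{prop}

\begin{proof}
By Lemmas \ref{diag} and \ref{key}, it is enough to show that $\sqrt\rho\,(|N_\delta-N_0|+|T_\delta-T_0|)\to0$ as $\delta\to0$, uniformly in $(k,\xi)$. On bounded sets of $(k,\xi)$ this follows from continuity, so let $\rho$ be large. By Lemma \ref{mbound} and \eqref{rec}, $m_k$ and $m_{k\pm1}$ are comparable with $\sqrt\rho$, and $m_{k+1}^{-1}-m_{k-1}^{-1}=O(k\rho^{-3/2})$. Hence
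\[
N_\delta-N_0=\delta k\,(m_{k+1}^{-1}-m_{k-1}^{-1})+O(\delta\rho^{-1/2})=O(\delta\rho^{-1/2}).
\]
Next, $|Z_\delta-Z_0|\le5\delta$, $|Z_0|\le C\rho$, and $|\Lambda_\ell(i\xi)|$ is comparable with $\sqrt\rho$. With $w=\ell+i\xi$ we have $|\Lambda_\ell(z)|=|\psi(w-\delta)\psi(w+7+\delta)|$. Stirling's formula gives $(\log\psi)''(w)=O(|w|^{-2})$ for large $w$ with $\re w\ge-1$. It follows that $\partial_\delta\log|\Lambda_\ell(z)|=O(\rho^{-1})$, and so $T_\delta-T_0=O(\delta\rho^{-1/2})$.
\end{proof}

\section{Boundedness and continuity of stable solutions}

\subsection{The interior estimate}
From now on $\delta$ is the constant of Proposition \ref{lower}.

\begin{prop}\label{point}
Under the hypotheses of Proposition \ref{upper},
\[
|u(0)|\le CK^{3/7}M^{4/7},\qquad\int_{B_R}f(u)\,dx\le CR^{7+\delta}K^{3/7}M^{4/7},\quad0<R\le2 .
\]
\end{prop}

\begin{proof}
Let $\bar\mu(\tau)$ be the mean of $r^{1-\delta}\mu$ over the sphere of radius $r=e^\tau$. Combine Propositions \ref{upper} and \ref{lower}, and keep only the term with $\ell=0$. This gives $\|\bar\mu\|_{H^{-1/2}(\R)}\le CK^{3/7}M^{4/7}$. Take a non-negative $\vartheta\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac12,1]$. Since $\mu\ge0$, for every $R>0$
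\[
\int_{B_R\setminus B_{R/2}}\mu\,dx\le C\int_\R\bar\mu(\tau)\,e^{(7+\delta)\tau}\vartheta(e^\tau/R)\,d\tau\le CR^{7+\delta}K^{3/7}M^{4/7}.
\]
Summing over dyadic annuli gives the second bound, and also $G\mu(0)\le CK^{3/7}M^{4/7}$. The first bound follows because $|u(0)-G\mu(0)|\le CK$ by Lemma \ref{loc}.
\end{proof}

\begin{thm}\label{main}
Let $1\le d\le8$, and let Assumption \ref{ass} hold in $B_1\subset\R^d$. Then
\begin{equation}\label{holder}
\|u\|_{C^\delta(\overline B_{1/2})}\le C\|u\|_*,
\end{equation}
where $\delta>0$ and $C$ are absolute constants.
\end{thm}

\begin{proof}
As explained in Section 2, we may take $d=8$. The quantity
\[
A=\sup_{x\in B_{3/4}}(\tfrac34-|x|)^8|u(x)|
\]
is finite. For $x\in B_{3/4}$ put $\varepsilon=(\frac34-|x|)/8$, and apply Proposition \ref{point} to $u(x+\varepsilon\,\cdot)$. For this function $K\le C\varepsilon^{-8}\|u\|_*$ and $M\le C\varepsilon^{-8}(\|u\|_*+A)$. We obtain
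\[
A\le C\|u\|_*^{3/7}(\|u\|_*+A)^{4/7},
\]
and hence $A\le C\|u\|_*$.

If $|x|\le\frac58$, then $\varepsilon\ge\frac1{64}$. The second bound of Proposition \ref{point} now shows that the integral of $f(u)$ over the ball of center $x$ and radius $R\le\frac1{32}$ is at most $C\|u\|_*R^{7+\delta}$. Choose $\zeta_1\in C_c^\infty(B_{5/8})$ with $0\le\zeta_1\le1$ and $\zeta_1=1$ on $B_{9/16}$, and put $v=G(\zeta_1f(u))$. For $x,x'\in\overline B_{1/2}$ and $h=|x-x'|$, a decomposition into dyadic annuli gives
\[
|v(x)-v(x')|\le C\|u\|_*\Big(\sum_{2^j\le h}2^{j\delta}+h\sum_{2^j>h}2^{j(\delta-1)}\Big)\le C\|u\|_*h^\delta .
\]
Lemma \ref{loc} bounds $u-v$ in $C^2(B_{1/2})$, and \eqref{holder} follows.
\end{proof}

\subsection{Extremal solutions}
Let $\Omega\subset\R^d$ be a bounded smooth domain. Let $f\in C^1([0,\infty))$ be non-decreasing, with $f(0)>0$ and $f(\tau)/\tau\to\infty$ as $\tau\to\infty$. Consider
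\[
Pu=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^d\setminus\Omega .
\]
We use two results of Ros-Oton and Serra \cite{RS}.
\begin{enumerate}
\item[(a)] There is $\lambda^*\in(0,\infty)$ such that for $0<\lambda<\lambda^*$ the problem has a minimal solution $u_\lambda$, which is positive, bounded and stable. As $\lambda\uparrow\lambda^*$, these solutions increase to a weak solution $u^*\in L^1(\Omega)$, called the extremal solution.
\item[(b)] If $\Omega$ is convex, there are $\varepsilon,C>0$, depending only on $\Omega$, such that every bounded positive solution satisfies $u(x)\le C\|u\|_{L^1(\Omega)}$ whenever $\operatorname{dist}(x,\partial\Omega)<\varepsilon$.
\end{enumerate}

\begin{cor}\label{extremal}
If $d\le8$, then $u^*$ is locally H\"older continuous in $\Omega$. If in addition $\Omega$ is convex, then $u^*\in L^\infty(\Omega)$.
\end{cor}

\begin{proof}
By (a), the norms $\|u_\lambda\|_{L^1}$ are bounded. Theorem \ref{main}, translated and rescaled, bounds $u_\lambda$ in $C^\delta$ on compact subsets of $\Omega$, uniformly in $\lambda$. For convex $\Omega$, (b) gives a uniform bound near the boundary. Now let $\lambda\uparrow\lambda^*$.
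\end{proof}

\section{Failure of the estimate from dimension nine on}

It is known that $-\log|x|$ is a singular stable solution for $d\ge9$ \cite{RS}. To see directly that \eqref{holder} fails for smooth solutions, we prescribe the solution and compute the potential from \eqref{readoff}.

\begin{thm}\label{nogo}
For $d\ge9$ there are smooth functions $u_\varepsilon$, $0<\varepsilon<1$, satisfying Assumption \ref{ass} in every ball, with positive, increasing, convex nonlinearities, such that $\|u_\varepsilon\|_*$ is bounded and $u_\varepsilon(0)\to\infty$ as $\varepsilon\to0$.
\end{thm}

\begin{proof}
It suffices to take $d=9$. Let $u=-\frac12\log(1+r^2)$, so that $\partial_ju=-x_j/(1+r^2)$. The fractional Laplacian of such a function is known explicitly \cite{DKK}; these functions belong to the family of examples in the introduction of \cite{AL}. The formula gives $P\partial_ju=V\partial_ju$ with
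\[
V=\tfrac{256}{63}\,(1+r^2)\;{}_2F_1\big(6,\tfrac32;\tfrac{11}2;-r^2\big).
\]
By Pfaff's transformation and Euler's integral,
\[
V=\tfrac{256}{63}(1+r^2)^{-1/2}J(q),\qquad q=\frac{r^2}{1+r^2},\qquad J(q)=\int_0^1\sqrt{1-q\tau}\,\beta(d\tau),
\]
where $\beta$ is the beta distribution with parameters $(\frac32,4)$ and mean $\frac3{11}$. Jensen's inequality gives
\[
rV\le\tfrac{256}{63}\sqrt{q(1-\tfrac3{11}q)}\le\tfrac{256}{63}\sqrt{\tfrac8{11}}<\tfrac{9\pi}8 .
\]
In $\R^9$ Herbst's inequality \cite{H} reads $\ip\varphi{P\varphi}\ge\frac{9\pi}8\int\varphi^2/r$. Hence $P-V\ge0$.

Define
\[
f(\tau)=\tfrac{256}{63}\int_{-\infty}^\tau e^\sigma J(1-e^{2\sigma})\,d\sigma .
\]
This function is positive, increasing and convex, and $f'(u)=V$. Thus $Pu-f(u)$ is constant. We have $Pu(x)=-c\int(u(x+h)-2u(x)+u(x-h))|h|^{-10}dh$, and splitting this integral at $|h|=r/2$ shows that $Pu=O(r^{-1}\log r)$ at infinity. Since $f(u)$ also tends to zero, $Pu=f(u)$. Finally take
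\[
u_\varepsilon(x)=u(x/\varepsilon)-\log\varepsilon=-\tfrac12\log(\varepsilon^2+|x|^2),
\]
with nonlinearity $\varepsilon^{-1}f(\tau+\log\varepsilon)$.
\end{proof}

\section{Appendix}

We prove Lemma \ref{key}. Write $N=N_0$ and $T=T_0$. From the definitions and \eqref{rec},
\begin{equation}\label{NT}
N=\frac{4(y+1)}{m_k}+\frac{a_+}{m_{k+1}}+\frac{a_-}{m_{k-1}},\qquad T^2=\big((5y+k^2-9)^2+25y\big)\frac{\rho\,\Pi_2}{\Pi_1\Pi_3},
\end{equation}
where $a_\pm=\frac{k\pm3}{2k}\big((k\mp4)^2+y\big)$. It suffices to show that $N\ge\kappa\sqrt\rho$ and $N^2/T^2\ge1+\kappa/\rho$. The first inequality will be evident from \eqref{N3} and \eqref{N4}. All decimal numbers below are exact, and coefficients are rounded only in inequalities.

\medskip\noindent
\emph{Case 1: $k=3$.} Here $N=(y+1)(4/m_3+1/m_4)$ and
\[
T^2=25(y+1)^2\frac{(y+9)(y+25)}{(y+4)(y+16)(y+36)} .
\]
Use the upper bound of Lemma \ref{mbound}, together with $\sqrt{1-7/\tau}\ge1-4/\tau$ for $\tau=y+16.25\ge16$. This gives
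\begin{equation}\label{N3}
N\ge\frac{5(y+1)(y+15.45)}{(y+16.25)\sqrt{y+9.25}} .
\end{equation}
The required bound on $N^2/T^2$ follows from
\begin{multline*}
(y+15.45)^2(y+4)(y+16)(y+36)-(y+16.25)^2(y+9.25)(y+9)(y+25)\\
\ge11y^4+543y^3+8861y^2+48234y+390 .
\end{multline*}

\medskip\noindent
\emph{A lower bound on $N$ for $k\ge4$.} Put $t=1/\rho\le\frac1{16}$, $b=y/\rho\in[0,1)$ and $\sigma=\rho+\frac14$. By \eqref{rec}, $m_km_{k\pm1}=\sigma\pm k$. Therefore
\[
N=\frac{4(y+1)}{m_k}+\gamma m_k,\qquad\gamma=\frac{a_+}{\sigma+k}+\frac{a_-}{\sigma-k}>0 .
\]
Using $a_++a_-=\rho-8$ and $k(a_+-a_-)=3\rho+48-8k^2$, we find
\[
\gamma\sigma=\rho-2-9b-tD,\qquad D=\frac{51.75+4.5b-9b^2+(12.375-0.5625b)t}{1-(\frac12-b)t+t^2/16}.
\]
We have $0<D\le54.6$. Indeed, the upper bound follows from
\[
2.85-4.5b+9b^2-(39.7-54.6b)t\ge0 .
\]
This inequality is linear in $t$, and at $t=0$ and $t=\frac1{16}$ it is a quadratic in $b$ with negative discriminant. In particular $\gamma\sigma\le\rho$, and the two bounds of Lemma \ref{mbound} give
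\[
N\sqrt\sigma\ge4(y+1)+\gamma\sigma-\tfrac b2-\tfrac t8\ge\rho(1+4b)+2-9.5b-54.725\,t .
\]
The right-hand side is positive and at most $\rho(1+4b)+2$. Multiplying by $\sqrt{\rho/\sigma}\ge1-t/8$, we arrive at
\begin{equation}\label{N4}
N\sqrt\rho\ge\rho+4y+\frac{15}8-\frac{10y+55}\rho .
\end{equation}

\medskip\noindent
\emph{Case 2: $k=4$.} Now $\rho=y+16$, and \eqref{N4} gives $N\rho^{3/2}\ge5y^2+87y+231$. By \eqref{NT} we have to compare two polynomials of degree eight. Their difference is
\begin{align*}
&(5y^2+87y+231)^2(y+1)(y+9)(y+25)(y+49)-(25y^2+95y+49)(y+16)^4(y+4)(y+36)\\
&\quad=275y^7+16380y^6+326414y^5+2414788y^4+2733234y^3\\
&\qquad\qquad-21865147y^2-8239018y+125883009\\
&\quad\ge275y^7+10^6\big(2(y^2-6)^2+2y^2-9y+53\big).
\end{align*}
This is at least $\kappa\rho^7$, as required.

\medskip\noindent
\emph{Case 3: $k\ge5$.} Now $t\le\frac1{25}$. Put $a=4b\in[0,4)$ and
\begin{gather*}
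W=1+a+\big(\tfrac{15}8-\tfrac52a\big)t-55t^2,\qquad U=(1+a-9t)^2+\tfrac{25}4at,\\
\pi_j=t^2\Pi_j=1+j^2(a-2)t+j^4t^2 .
\end{gather*}
Then \eqref{N4} says that $N\ge W\sqrt\rho$, where $W\ge\frac12$. So \eqref{NT} gives $N^2/T^2\ge W^2\pi_1\pi_3/(U\pi_2)$. As $U\pi_2$ is positive and bounded, it is enough to prove that
\[
F:=t^{-1}(W^2\pi_1\pi_3-U\pi_2)\ge0.3 .
\]
Expanding, $F=\sum_{j=0}^7F_j(a)t^j$, where
\begin{align*}
F_0&=9.75-7.5a-5a^2+6a^3,\\
F_1&\ge-304.5+89a+179a^2-68a^3+9a^4=:E_1,\\
F_2&\ge3121.9+909a-1830a^2+321a^3-45a^4,\\
F_3&\ge-7306-17091a+7695a^2-1750a^3\ge-7306-17091a,\\
F_4&\ge-65367+81927a-24030a^2+3037a^3\ge-65367,\\
F_5&\ge385449-186632a+52481a^2\ge200000,\\
F_6&\ge-561207,\qquad F_7>0 .
\end{align*}
Since $t\le\frac1{25}$, it follows that
\[
F\ge F_0+E_1t+E_2t^2,\qquad E_2=2725+225a-1830a^2+321a^3-45a^4 .
\]
Introduce
\begin{align*}
A_1&=F_0-E_2/625=5.39-7.86a-2.072a^2+5.4864a^3+0.072a^4,\\
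A_2&=F_0+E_1/25+E_2/625=1.93-3.58a-0.768a^2+3.7936a^3+0.288a^4 .
\end{align*}
If $E_2\le0$, concavity in $t$ gives $F\ge\min(F_0,A_2)$. If $E_2>0$, the inequality $(25t)^2\ge50t-1$ gives $F\ge\min(A_1,A_2)$.

Finally, for $a\ge0$ and $p_3>p_2\ge0$, $p_1\ge0$, the inequality $a^3\ge a^2-\frac4{27}$ and minimization in $a$ give
\[
p_0-p_1a-p_2a^2+p_3a^3\ge p_0-\frac{4p_2}{27}-\frac{2p_1}3\sqrt{\frac{p_1}{3(p_3-p_2)}} .
\]
Dropping the quartic terms, this yields $F_0\ge1.1$, $A_1\ge0.49$ and $A_2\ge0.31$. The proof of Lemma \ref{key} is complete. \qed

\end{document}
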